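\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\pnt}[2]{\par\medskip\noindent\refstepcounter{para}\label{#1}{\bf \thepara\ #2}}
\newcommand{\proof}{\par\smallskip\noindent{\bf Proof: }}
\newcommand{\step}[1]{\par\smallskip\noindent{\em #1}}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sh}{{\rm sh}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Hc}{{\cal H}}
\newcommand{\Ec}{{\cal E}}
\newcommand{\Sc}{{\cal S}}
\newcommand{\eps}{\varepsilon}

\title{Shafarevich maps and square integrable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a Galois cover of a smooth projective variety $X$ whose group has no infinite amenable normal subgroup. We show that the dimension $d$ of the associated Shafarevich variety is the least degree of a nonzero $L^2$ holomorphic form on $U$, and that the forms of degree $d$ define the Shafarevich map. If $d=\dim X$, then $\chi(X,K_X)>0$. Consequently, every smooth projective variety with $\chi(X,K_X)\le 0$ is fibered by subvarieties whose fundamental group has amenable image in $\pi_1(X)$. No linearity or residual finiteness is assumed.
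\end{abstract}

\section{Introduction}
Shafarevich asked whether the universal cover of a smooth projective variety $X$ is holomorphically convex. When it is, its holomorphic functions define a morphism which contracts the subvarieties whose fundamental group has finite image in $\pi_1(X)$. The answer is positive for linear fundamental groups \cite{EKPR}, but negative in general \cite{OA1,OA2}. A rational Shafarevich map always exists, by Campana \cite{Cam} and Koll\'ar \cite{Kol}. It is constructed from spaces of cycles, and one would like to obtain it from holomorphic objects on the cover.

The model is the Albanese morphism, which can be built either from flat line bundles or from holomorphic one forms. Hein \cite{Hei} extends the first method to flat unitary bundles of rank $r$. The resulting maps ${\rm alb}_r$ see only those finite dimensional representations which can be deformed. Here we extend the second method, using square integrable forms of higher degree. Our main result is the following (theorem \ref{main}).

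\medskip
{\em Let $U\to X$ be a Galois cover whose group has no infinite amenable normal subgroup, and let $d$ be the dimension of its Shafarevich variety. Then $d$ is the least degree of a nonzero $L^2$ holomorphic form on $U$, and the forms of degree $d$ define the Shafarevich map. If $d=\dim X$, then $\chi(X,K_X)>0$.}
\medskip

For varieties of maximal Albanese dimension, Green and Lazarsfeld \cite{GL} prove $\chi(X,K_X)\ge0$. Ein and Lazarsfeld \cite{EL} show that equality forces the Albanese image to be fibered by tori. Koll\'ar \cite[18.12.1]{Kol} conjectured the inequality for generically large fundamental groups, and Deng and Wang \cite{DW} prove it in the presence of a generically large complex linear representation (see also \cite{JZ}). Gromov \cite{Gro} obtains $L^2$ forms, and the strict inequality, for K\"ahler hyperbolic manifolds. These results rely on a linear representation or on a special metric. Our hypothesis concerns only the abstract group, and any group satisfies it after division by its amenable radical. We thus get an analogue of the theorem of Ein and Lazarsfeld for arbitrary fundamental groups (corollary \ref{EL}). Whether ``amenable'' can be replaced there by ``virtually abelian'' is not decided here.

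In section \ref{TOOLS} we recall the Shafarevich map and some analytic facts. In section \ref{THETA} we use almost plurisubharmonic functions to build an invariant partition of unity on $U$. Its differentials have an asymptotic rank $k$. In section \ref{PROP} we run the \v Cech--Dolbeault zigzag of the volume form against this partition. The zigzag is obstructed at step $k$, and the obstruction is an almost holomorphic $L^2$ form of degree $k$. This is the central point of the paper.

In section \ref{LIMIT} we pass to a limit and prove that $k=\dim U$ for generically large $U$. Here we follow three known ideas. Limits with values in a unitary representation go back to Mok \cite{Mok} and Korevaar--Schoen \cite{KS}. Fibers of finite volume appear in \cite{Gro}. Carri\`ere and Ghys \cite{CG} use nondiscrete free groups to contradict amenability. Section \ref{MAIN} contains the main theorem, and the last section gives examples.

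\medskip\noindent
{\bf Notations.} Varieties are complex and coverings are connected. We write $\|\cdot\|_K$ for the $L^2$ norm on $K$, and $\|\cdot\|$ if $K=U$. The letter $C$ denotes constants which do not depend on the large parameter $T$ introduced in \ref{sets}.

\section{The Shafarevich map and some analytic tools}\label{TOOLS}

\pnt{shaf}{The Shafarevich map.}
Let $U\to X$ be a Galois cover of a smooth projective variety, with group $\Gamma$. By \cite{Cam,Kol} there is a dominant rational map $\sh_\Gamma:X\dashrightarrow\Sh_\Gamma(X)$ with connected fibers and the following property. A subvariety through a very general point lies in a fiber if and only if the fundamental group of its normalization has finite image in $\Gamma$. Thus the very general fibers lift to the maximal compact irreducible analytic subsets through very general points of $U$.

\pnt{setup}{The setup.}
We need to allow finite stabilizers. Until \ref{vanish}, $U$ is a connected complex manifold of dimension $n\ge1$ on which a discrete group $\Gamma$ acts holomorphically, properly and cocompactly. We assume that there is an equivariant hermitian line bundle $L$ with positive curvature $\omega$. The K\"ahler metric $\omega$ is complete. After passing to a power of $L$, H\"ormander's estimates show that the $L^2$ sections generate $L$. We call $U$ {\em generically large} if the union of its compact irreducible analytic subsets of positive dimension has measure zero.

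Fix connected open sets $D\Subset D'\Subset U$ such that $\Gamma D=U$ and $D'$ contains the $1$-neighborhood of $D$. Fix a finite symmetric generating set $S$ containing all $s$ with $sD'\cap D'\ne\emptyset$. Then $D'\subset SD$. Choose a smooth $\kappa\ge0$ with compact support in $D$ and $\sum_\gamma\kappa\circ\gamma=1$. For an invariant form $\alpha$ of top degree put $\int_{U/\Gamma}\alpha=\int_U\kappa\alpha$. This integral satisfies Stokes' formula. For a finite set $Y\subset\Gamma$ put $\zeta_Y=\sum_{\gamma\in YS}\kappa\circ\gamma^{-1}$. This function equals $1$ on $YD'$, is supported in $YSD$, and has derivatives bounded independently of $Y$.

\pnt{psh}{Plurisubharmonic functions.}
A smooth function $v$ is {\em $\omega$-psh} if $\omega+\ddb v\ge0$. We use the compactness theorem for plurisubharmonic functions and the uniform version of Skoda's integrability theorem (see \cite{Dem,Zer}). They give, for each nonempty open $K\Subset U$, constants $c_0>0$ and $C$ with
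\begin{equation}\label{skoda}
\int_K\exp\Big(\frac{c_0|v|}{1+\inf_K|v|}\Big)\le C
\qquad\mbox{for all $\omega$-psh functions $v\le0$ on $U$.}
\end{equation}

\pnt{BK}{The Bochner--Kodaira formula.}
For a $(j,0)$-form $\theta$ put $\theta^\sharp=\theta\wedge\omega^{n-j}/(n-j)!$. This is an isometry onto the $(n,n-j)$-forms. If $\Theta=i\sum\lambda_l\,\xi_l\wedge\bar\xi_l$ in a unitary coframe, we write
$$\Theta[\theta]=\sum\lambda_l|\xi_l\wedge\theta|^2 .$$
Let $\|\cdot\|_\phi$ be the norm with a smooth weight $e^{-\phi}$, and let $\Ec_\phi(\alpha)=\|\db\alpha\|^2_\phi+\|\db^*_\phi\alpha\|^2_\phi$. For compactly supported $\theta$ we have (see \cite{Ber})
\begin{equation}\label{bk}
\Ec_\phi(\theta^\sharp)=\|\db\theta\|_\phi^2+\int(\ddb\phi)[\theta]\,e^{-\phi}.
\end{equation}
By completeness, the inequalities deduced from it extend to all $L^2$ forms of finite energy.

We note a consequence, which is Catlin's device \cite{Cat}. If $0\le w\le1$ and $\eps\omega+\ddb w\ge0$, then
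\begin{equation}\label{catlin}
\int(\eps\omega+\ddb w)[\theta]\le C\,(\|\db\theta\|^2+\eps\|\theta\|^2).
\end{equation}
Indeed, $\phi=e^w/6$ satisfies $\ddb\phi\ge\phi\,\ddb w+2i\partial\phi\wedge\db\phi$. Moreover
$$|\db^*_\phi\theta^\sharp|^2\le2|\db^*\theta^\sharp|^2+2(i\partial\phi\wedge\db\phi)[\theta].$$
So (\ref{catlin}) follows from (\ref{bk}) for the weights $\phi$ and $0$.

\pnt{remez}{Lemma.}
{\em Let $B\Subset B'$ be coordinate balls. For each $\eps>0$ there is a $C$ with the following properties.

(1) If $h$ is a holomorphic map from $B'$ to a Hilbert space and $E\subset B$ has positive measure, then
$\|h\|_B\le\eps\|h\|_{B'}+C\,\vol(E)^{-C}\int_E|h|$.

(2) If $\theta$ is a $(j,0)$-form on $D'$ and $E\subset D$ has positive measure, then}
$$\|\theta\|_D\le\eps\|\theta\|_{D'}+C\,\vol(E)^{-C}\,(\|\theta\|_E+\|\db\theta\|_{D'}).$$

\proof
(1) We may assume $\|h\|_{B'}=1$ and $\|h\|_B>\eps$. Then $\log|h|$ belongs to a compact family of plurisubharmonic functions, so $\int_B|h|^{-a}\le C$ for some $a=a(\eps)>0$. Hence $|h|\ge(\vol(E)/2C)^{1/a}$ on half of $E$.

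(2) Cover $\bar D$ by finitely many balls $B$ with $B'\Subset D'$. One of them contains a fixed proportion of $E$. On $B'$ the form $\theta$ is at distance at most $C\|\db\theta\|_{D'}$ from a holomorphic form. So (1) gives the inequality with $\|\theta\|_B$ on the left, for any $\eps$. It remains to see that
$$\|\theta\|_D\le\tfrac\eps2\|\theta\|_{D'}+C(\|\theta\|_B+\|\db\theta\|_{D'}).$$
Otherwise Montel's theorem would produce a nonzero holomorphic form on $D'$ which vanishes on $B$.
\qed

\pnt{smooth}{Smoothing.}
An invariant parametrix of the Dolbeault complex (see \cite{Ati}) gives operators $P$ and $H$ with
$$1=P+\db H+H\db,\qquad P\db=\db P .$$
Their kernels are invariant and supported within distance $1$ of the diagonal. The kernel of $P$ is smooth. The operator $H$ is pseudodifferential of order $-1$, so its kernel is integrable.

\section{The form $\Theta$}\label{THETA}

\pnt{hole}{Lemma.}
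{\em For each $t\ge1$ there is an $\omega$-psh function $g_t\le0$ with $g_t\le-t$ on $D$, which is supported in at most $Ct^n$ translates of $D$. The constant $C$ does not depend on $t$.}

\proof
For a closed space $W$ of $L^2$ holomorphic sections of $L$, let $b_W=\sum|s_i|^2$ be the sum over an orthonormal basis. For the whole space this is a positive invariant function $b$. Cover $\bar D$ by finitely many small balls, and let $W$ consist of the sections vanishing to order $N$ at their centers. The codimension of $W$ is at most $CN^n$, and $b_W\le Ce^{-N}b$ on $D$ by the Schwarz lemma.

The function $a=1-b_W/b=b_{W^\perp}/b$ has integral at most $CN^n$. By Cauchy's estimates there is a set $Y\ni1$ with $|Y|\le CN^n$ such that $\|a\|_{C^2(\gamma D)}\le1/2$ for $\gamma\notin Y$. Put
$$g=\log\frac{1-a+e^{-N}}{1+e^{-N}}\le0 .$$
Since $b_W+e^{-N}b$ is a sum of squared norms of sections, we have $\ddb g\ge-C\omega$. Outside $YD$ the $C^2$ norm of $g$ is bounded. Thus $\zeta_Yg/C$ is $\omega$-psh, and it suffices to take for $N$ a large multiple of $t$.
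\qed

\pnt{sets}{The sets $A(r)$.}
Let $T$ be large. For $r\ge1$ let $A(r)$ be the set of all $\gamma\in\Gamma$ such that, for every $\omega$-psh function $v\le0$ on $U$,
$$v\le-rT\ \mbox{ on }D\quad\Longrightarrow\quad v\le-T\ \mbox{ on }\gamma D .$$
These sets contain $1$ and increase with $r$. Applying the definition to $v/q$, with $q\ge1$, we see that $v\le-rqT$ on $D$ implies $v\le-qT$ on $A(r)D$. This gives the first of the properties
\begin{equation}\label{A}
A(r)A(q)\subset A(rq),\qquad S\subset A(r_S),\qquad |A(r)|\le C(rT)^n .
\end{equation}
The second holds by (\ref{skoda}), with a constant $r_S>1$ independent of $T$. The third follows by testing with $g_{rT}$. For a tuple $I=(\gamma_1,\dots,\gamma_j)$ we put $A_I(r)=\bigcap\gamma_iA(r)$.

\pnt{weight}{Lemma.}
{\em Given a nonempty tuple $I$ and $r,q\ge1$, there is a smooth function $u:U\to[1/q,3]$ such that, with $\nu(\gamma)=\inf_{\gamma D'}u$,

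(1) $u\ge1$ on $A_I(r)D$, and $\nu(\gamma)\le3/q$ for $\gamma\notin A_I(rq)$;

(2) $\ddb u\le\omega/(qT)$;

(3) $\int_{\gamma D'}e^{c_0u/\nu(\gamma)}\le C$ and $\nu(\gamma s)\le C\nu(\gamma)$ for all $\gamma\in\Gamma$ and $s\in S$.

\noindent The constants do not depend on $I,r,q$.}

\proof
Put $g=g_{rqT}$. There are only finitely many $\gamma\notin A(rq)$ for which $\gamma D$ meets the support of $g$. For each of them choose an $\omega$-psh function $v_\gamma\le0$ with $v_\gamma\le-rqT$ on $D$ and $\sup_{\gamma D}v_\gamma>-T$. Let $m$ be the maximum of the constant $-qT$ and of the translates of $g$ and the $v_\gamma$ by the entries of $I$. A regularized maximum gives an $\omega$-psh function $v$ with $m-1\le v\le m$. Then $v\le-qT$ on $A_I(r)D$, and $\sup_{\gamma D}v>-T-1$ for $\gamma\notin A_I(rq)$. We take $u=(T-v)/(qT)$. Property (3) follows from (\ref{skoda}).
\qed

\pnt{expo}{Growth exponents.}
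We let $T\to\infty$ along a sequence for which
$$h(\delta)=\lim\frac{\log|A(T^\delta)|}{\log T}$$
exists for every rational $\delta>0$. All estimates below are meant for large $T$ in this sequence. Put $h_0=\inf h(\delta)$. Choose $q_T=T^{o(1)}$ with an exponent tending to zero so slowly that $q_T\ge(\log T)^2$ and
$$V:=|A(q_T)|=T^{h_0+o(1)} .$$
Then $|A(r)|\le T^{o(1)}V$ whenever $r=T^{o(1)}$. For rational $\delta>0$ we put
$$\beta=\beta(\delta)=\delta+2\big(h((6n+12)\delta)-h_0\big).$$
This number tends to zero with $\delta$. Ruzsa's triangle inequality (see \cite{Tao}) gives $|A|\,|AA^{-1}|\le|AA|^2$ for any finite subset $A$ of a group. By (\ref{A}) we obtain
\begin{equation}\label{ruzsa}
|A(r)A(r)^{-1}|\le T^\beta V\qquad\mbox{for } r\le T^{(3n+6)\delta}.
\end{equation}

\pnt{theta}{The form $\Theta$.}
Let $u$ be given by lemma \ref{weight} for $I=(1)$ and $r=q=q_T$. Fix a smooth function $\varrho:\mathbb R\to[0,1]$ which is $0$ below $1/2$ and $1$ above $1$. Put
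$$\psi=\zeta_{A(q^2)}\,\varrho(u),\qquad\psi_\gamma=\psi\circ\gamma^{-1},\qquad
\chi_\gamma=\psi_\gamma\Big/\sum_{\gamma'}\psi_{\gamma'} .$$
The function $\psi$ equals $1$ on $A(q)D$ and is supported in $A(q^3)D$. So $\sum\psi_\gamma\ge V$, and each point lies in the support of at most $T^{o(1)}V$ of the $\psi_\gamma$. The $\chi_\gamma$ are a partition of unity with $V\sum\chi_\gamma^2\le1$. We define the invariant form
$$\Theta=V\sum_\gamma i\partial\chi_\gamma\wedge\db\chi_\gamma .$$
Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be its eigenvalues, and let $\sigma_j$ be their elementary symmetric functions. By the Cauchy--Binet formula,
\begin{equation}\label{binet}
V^j\sum_{\gamma_1,\dots,\gamma_j}|\db\chi_{\gamma_1}\wedge\dots\wedge\db\chi_{\gamma_j}|^2=j!\,\sigma_j .
\end{equation}

\pnt{domin}{Lemma.}
{\em There is an invariant set $Z\subset U$ with $\vol(Z\cap D)\le C/T$ and the following property. If $Y$ lies in a left translate of $A(T^{(3n+5)\delta})$, then there is a smooth function $w:U\to[0,1]$ with
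$$\omega_w:=\omega/T+\ddb w\ge0\ \mbox{ on }U,\qquad\omega_w\ge T^{-2\beta}\,\Theta\ \mbox{ on }YD\setminus Z .$$
If $Y$ is a single element, then $T^{-2\beta}$ can be replaced by $T^{-o(1)}$. Moreover, $\int_D\sigma_j\le T^{o(1)}$ for all $j$.}

\proof
Let $Z$ be the union of the translates of $\{d\zeta_{A(q^2)}\ne0,\ u\ge1/2\}$. This last set is covered by the $\gamma D$ with $\gamma\in A(q^3)\setminus A(q^2)$. By lemma \ref{weight} its volume is at most $C|A(q^3)|e^{-c_0q/6}\le1/T$.

On $YD$ only the $\psi_\gamma$ with $\gamma\in Y^*=YSA(q^3)^{-1}$ occur. Let $w$ be the average of $\frac19(3-u\circ\gamma^{-1})^2$ over $\gamma\in Y^*$. We have
$$\ddb(3-u)^2\ge2i\partial u\wedge\db u-6\omega/T,\qquad
i\partial\psi\wedge\db\psi\le C\,(i\partial u\wedge\db u+1_Z\,\omega).$$
The Cauchy--Schwarz inequality gives $\Theta\le T^{o(1)}V^{-1}\sum i\partial\psi_\gamma\wedge\db\psi_\gamma$. Therefore $\omega_w\ge0$, and on $YD$
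$$\Theta\le T^{o(1)}\Big(\frac{|Y^*|}{V}\,\omega_w+1_Z\,\omega\Big).$$
Now (\ref{ruzsa}) gives the lower bounds for $\omega_w$. The last assertion follows from the case $Y=\{1\}$ and the Chern--Levine--Nirenberg inequality.
\qed

\pnt{rank}{The number $k$.}
Put $m_j=\int_D\min(1,\lambda_j)$. Passing to a subsequence, we may assume that each $\log m_j/\log T$ converges in $[-\infty,0]$. Let $k$ be the number of $j\in\{1,\dots,n\}$ for which the limit is $0$. If $k\ge1$, the invariant set $E=\{\lambda_k\ge m_k/(2\,\vol D)\}\setminus Z$ satisfies
\begin{equation}\label{E}
\vol(E\cap D)\ge T^{-o(1)},\qquad\lambda_k\ge T^{-o(1)}\ \mbox{ on }E .
\end{equation}
Furthermore, there is a number $\mu\in(0,1)$ with
\begin{equation}\label{small}
\int_D\sigma_{k+1}^{1/2}\le T^{-\mu}.
\end{equation}
For $k=n$ this is trivial, as $\sigma_{n+1}=0$. For $k<n$ choose $\mu$ with $m_{k+1}\le T^{-8\mu}$. The part of $D$ where $\lambda_{k+1}>T^{-4\mu}$ has volume at most $T^{-4\mu}$, and elsewhere $\sigma_{k+1}\le CT^{-4\mu}\sigma_k$. By lemma \ref{domin} and the Cauchy--Schwarz inequality, both parts contribute at most $T^{-2\mu+o(1)}$.

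Note that $\Theta$, $k$, $E$ and $\mu$ do not depend on $\delta$.

\section{Properties of the form $\Theta$}\label{PROP}

\pnt{hardy}{Lemma.}
{\em Fix $\delta$ and $p>0$. Let $Y$ be a nonempty subset of a left translate of $A(T^{(3n+4)\delta})$, and let $w$ be given by lemma \ref{domin} for $YA(T^\delta)$. Let $u$ and $\nu$ be as in lemma \ref{weight}, for any $I,r,q$, and put $e^{-\phi}=u^pe^{-w}$. Then every $(j,0)$-form $\theta$ with $j<k$ satisfies}
$$\sum_{\gamma\in Y}\nu(\gamma)^p\|\theta\|^2_{\gamma D}\le T^{3\beta}\big(\Ec_\phi(\theta^\sharp)+T^{-1}\|\theta\|_\phi^2\big).$$

\proof
We have $\ddb\phi\ge\omega_w-(p+1)\omega/T$. Since $j<k$, we also have $\Theta[\theta]\ge\lambda_k|\theta|^2$. So (\ref{bk}) and (\ref{E}) give
\begin{equation}\label{first}
\|\db\theta\|_\phi^2+\int_{E\cap YA(T^\delta)D}|\theta|^2e^{-\phi}\le T^{2\beta+o(1)}\big(\Ec_\phi(\theta^\sharp)+T^{-1}\|\theta\|_\phi^2\big).
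\end{equation}
Let $l(\gamma)$ be the least $l$ with $\gamma\in YS^l$, and put $a(\gamma)=r_S^{-l(\gamma)/\delta}$. Then $a=1$ on $Y$, and $a\le1/T$ outside $YA(T^\delta)$. Consider the finite quantity
$$M=\sum_{\gamma\in\Gamma}a(\gamma)\nu(\gamma)^p\|\theta\|^2_{\gamma D}.$$
The terms with $\gamma\notin YA(T^\delta)$ contribute at most $CT^{-1}\|\theta\|^2_\phi$. To the other terms we apply lemma \ref{remez}(2) with the set $E\cap\gamma D$. The weight $a\nu^p$ changes by a bounded factor under $\gamma\mapsto\gamma s$, and $\nu(\gamma)^p\le Ce^{-\phi}$ on $\gamma D'$. Hence these terms contribute at most $C\eps^2M$ plus $T^{o(1)}$ times the left side of (\ref{first}). We fix $\eps$ with $C\eps^2\le1/2$.
\qed

\medskip
For a smooth form $\alpha$ and $Y\subset\Gamma$ we write $|\alpha|_Y^2=\sum_{\gamma\in Y}\sup_{\gamma D}|\alpha|^2$.

\pnt{solve}{Lemma.}
{\em Fix $\delta$ and $c>0$. Let $I$ be a nonempty tuple, $1\le r\le T^{(3n+1)\delta}$, and $Y_l=A_I(rT^{l\delta})$. Let $\tau$ be a smooth $(n,n-j)$-form with $0\le j\le k$. Put $x=|\tau|_{Y_3}$ and $y=|\db\tau|_{Y_3}$. Then there are smooth forms $\rho,\eta$ and a $(j,0)$-form $\theta$ on $U$ with
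$$\tau=\db\rho+\eta+P\theta^\sharp\ \mbox{ on }Y_0D,\qquad|\eta|_{Y_0}\le T^{3\beta}(y+T^{-c}x),$$
and with the following bounds, uniformly in $I$, $r$ and $\tau$.

(1) If $j<k$, then $|\rho|_{Y_0}\le T^{3\beta}x$ and $|P\theta^\sharp|_{Y_0}\le T^{3\beta-\mu/2}x$.

(2) If $j=k$, then $|\rho|_{Y_0}\le CT^{\mu/2}x$ and $\|\theta\|^2+T^\mu\|\db\theta\|^2\le CT^{2c}x^2$.}

\proof
We may assume $Y_0\neq\emptyset$. Note that $Y_lS^2\subset Y_{l+1}$. Take $u$ from lemma \ref{weight} for the data $(I,rT^\delta,T^\delta)$. Let $\phi$ be as in lemma \ref{hardy}, with $Y=Y_3$ and $p=2c/\delta$. Then $e^{-\phi}\ge e^{-1}$ on $Y_1D$, and $e^{-\phi}\ge e^{-1}T^{-2c}$ everywhere.

For a smooth form $\alpha$ with compact support in $Y_3D$ put
$$|\alpha|_\nu^2=\sum_{\gamma\in Y_3}\nu(\gamma)^p\sup_{\gamma D}|\alpha|^2 .$$
Lemma \ref{weight}(3) gives $\|e^{-\phi}\|_{\gamma D}\le C\nu(\gamma)^p$. Hence
$$\|\alpha\|_\phi\le C|\alpha|_\nu,\qquad
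|\langle\alpha,\alpha'\rangle_\phi|^2\le C|\alpha|^2_\nu\sum_{\gamma\in Y_3}\nu(\gamma)^p\|\alpha'\|^2_{\gamma D}.$$
Let $\Delta_\phi$ be the $\db$-Laplacian for the weight $\phi$, and put $G=(\Delta_\phi+T^{-\mu})^{-1}$. We apply the last inequality to $\alpha'=G\alpha$ and use lemma \ref{hardy}. For $\alpha$ of type $(n,n-i)$ this gives
\begin{equation}\label{resolvent}
\Ec_\phi(G\alpha)+T^{-\mu}\|G\alpha\|_\phi^2=\langle\alpha,G\alpha\rangle_\phi\le
\begin{cases}T^{4\beta}|\alpha|_\nu^2&\mbox{if }i<k,\\ CT^\mu|\alpha|_\nu^2&\mbox{for all }i,\end{cases}
\end{equation}
the second bound being just $\|G\|\le T^\mu$.

Now take $\alpha=\zeta_{Y_2}\tau$. Then $|\alpha|_\nu\le Cx$. Since $\nu^p\le CT^{-2c}$ outside $Y_2$, we have $|\db\alpha|_\nu\le C(y+T^{-c}x)$. Put
$$\rho=P\db_\phi^*G\alpha+H\alpha,\qquad\eta=P\db^*_\phi G\db\alpha+H\db\alpha,\qquad\theta^\sharp=T^{-\mu}G\alpha .$$
As $G$ and $P$ commute with $\db$, we get $\alpha=\db\rho+\eta+P\theta^\sharp$. For any form $\alpha'$ we have $|P\alpha'|_{Y_0}\le C\|\alpha'\|_\phi$ and $|H\alpha'|_{Y_0}\le C|\alpha'|_{Y_1}$, and $\alpha=\tau$ on $Y_1D$. So the bounds for $\eta$, $\rho$ and $P\theta^\sharp$ follow from (\ref{resolvent}), applied to $\db\alpha$ with $i=j-1$ and to $\alpha$ with $i=j$. Finally, (\ref{bk}) gives $\|\db\theta\|^2_\phi\le\Ec_\phi(\theta^\sharp)+CT^{-1}\|\theta\|^2_\phi$. Thus $\|\theta\|_\phi^2+T^\mu\|\db\theta\|_\phi^2\le Cx^2$, and removing the weight costs a factor $CT^{2c}$.
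\qed

\pnt{almost}{Theorem.}
{\em There are numbers $r_T=T^{o(1)}$ and $(k,0)$-forms $\theta_T$ on $U$ with}
$$\|\theta_T\|_{A(r_T)D}=1,\qquad\|\theta_T\|^2+T^\mu\|\db\theta_T\|^2\le T^{o(1)}.$$

\proof
By a diagonal argument it is enough to treat each small $\delta$, with $T^{2\delta}$ in place of $r_T$ and $T^{O(\beta)}$ in place of $T^{o(1)}$. Here and below, the constants in $O(\beta)$ depend only on $n$.

\step{Step 1: Cochains.}
A $j$-cochain is an equivariant family $\alpha=(\alpha_I)_{I\in\Gamma^j}$ of smooth forms on $U$. In particular, a $0$-cochain is an invariant form. Put
$$|\alpha|_r^2=V^{-j}\sum_{I:\,1\in A_I(r)}\sup_D|\alpha_I|^2 .$$
For $j\ge1$ this is $V^{-j}\sum|\alpha_I|^2_{A_I(r)}$, summed over the tuples with first entry $1$. Let $\check d$ be the \v Cech differential, that is, the alternating sum over the omission of one index. For $r\le T^{(3n+4)\delta}$ we have
$$|\check d\alpha|_r\le(j+1)(|A(r)|/V)^{1/2}|\alpha|_r\le T^\beta|\alpha|_r .$$

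\step{Step 2: Two integrals.}
Let $\alpha$ be a $j$-cochain and $\alpha'$ a $(j+1)$-cochain, both of $(n,n-j)$-forms. Put
\begin{align*}
J(\alpha)&=\int_{U/\Gamma}\sum\db\chi_{\gamma_1}\wedge\dots\wedge\db\chi_{\gamma_j}\wedge\alpha_{\gamma_1\dots\gamma_j},\\
J'(\alpha')&=\int_{U/\Gamma}\sum\chi_{\gamma_0}\,\db\chi_{\gamma_1}\wedge\dots\wedge\db\chi_{\gamma_j}\wedge\alpha'_{\gamma_0\dots\gamma_j}.
\end{align*}
On $D$ only tuples with $1\in A_I(T^\delta)$ contribute. So (\ref{binet}) gives
\begin{equation}\label{J}
|J(\alpha)|\le C|\alpha|_{T^\delta}\int_D\sigma_j^{1/2},\qquad|J'(\alpha')|\le C|\alpha'|_{T^\delta}\int_D\sigma_j^{1/2}.
\end{equation}
From $\sum\chi_\gamma=1$ and $\sum\db\chi_\gamma=0$ we get $J'(\check d\alpha)=J(\alpha)$. For $j\ge1$, Stokes' formula gives $J'(\db\alpha)=\pm J(\alpha)$.

\step{Step 3: The zigzag.}
Let $\rho^0$ be the constant multiple of $\omega^n$ with $J(\rho^0)=1$. Put $r_j=T^{(3(k+1-j)+1)\delta}$, and let $0<c\le\mu/2$. Suppose that the $j$-cochain $\rho^j$ is given, with $j\le k$. We apply lemma \ref{solve}, with $r=r_{j+1}$, to those components of $\check d\rho^j$ whose first index is $1$, and extend the result by equivariance. We obtain $(j+1)$-cochains with
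\begin{equation}\label{zig}
\check d\rho^j=\db\rho^{j+1}+\eta^j+P(\theta^j)^\sharp\qquad\mbox{on the sets }A_I(r_{j+1})D .
\end{equation}
Applying $\check d$ gives $\db\check d\rho^{j+1}=-\check d(\eta^j+P(\theta^j)^\sharp)$ on the sets $A_I(r_{j+1})D$. Put $x_j=|\check d\rho^j|_{r_j}$ and $y_j=|\db\check d\rho^j|_{r_j}$. Then $x_0\le T^{2\beta}$ and $y_0=0$. For $j<k$ we have
$$x_{j+1}\le T^{4\beta}x_j,\qquad y_{j+1}\le T^{4\beta}(y_j+2T^{-c}x_j).$$
Thus $x_j\le T^{O(\beta)}$ for $j\le k$. The cochains $\eta^j$ for $j\le k$, and $P(\theta^j)^\sharp$ for $j<k$, have norm $|\cdot|_{T^\delta}$ at most $T^{O(\beta)-c}$.

\step{Step 4: The obstruction.}
We take for $c$ a large multiple of $\beta$, the factor depending only on $n$. This is allowed if $\delta$ is small. By (\ref{J}) and lemma \ref{domin}, the values of $J'$ on the error terms of step 3 then tend to zero. Applying $J'$ to (\ref{zig}) for $j<k$, we find $|J(\rho^k)|\to1$. On the other hand, (\ref{small}) and lemma \ref{solve}(2) give
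$$|J(\rho^{k+1})|\le T^{O(\beta)-\mu/2}\to0 .$$
So (\ref{zig}) for $j=k$ shows that $|J'(P(\theta^k)^\sharp)|\to1$. Summing over the tuples with first entry $1$, we get from (\ref{J}) and lemma \ref{solve}(2)
\begin{gather*}
V^{-k-1}\sum\|\theta^k_I\|^2_{A(T^{2\delta})D}\ge T^{-o(1)},\\
V^{-k-1}\sum\big(\|\theta^k_I\|^2+T^\mu\|\db\theta^k_I\|^2\big)\le T^{O(\beta)}.
\end{gather*}
Hence a multiple of one of the forms $\theta^k_I$ has the required properties.
\qed

\section{The limit of the forms $\theta_T$}\label{LIMIT}

\pnt{system}{Tempered systems.}
A {\em tempered system of degree $j$} is a nonzero Hilbert space $\Hc$ of closed holomorphic $j$-forms on $U$, with continuous evaluation maps, such that

\smallskip
(1) $\Gamma$ acts unitarily on $\Hc$, and this representation is weakly contained in the regular representation;

(2) at each point of $U$, all forms in $\Hc$ are multiples of one decomposable covector.
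\smallskip

\noindent
By (2), evaluation defines an equivariant meromorphic map $\Phi:U\dashrightarrow\mathbb P(\Hc^*)$. If $\theta$ and $f\theta$ belong to $\Hc$, then $df\wedge\theta=0$. So the generic rank of $\Phi$ is at most $j$.

\pnt{exist}{Proposition.}
{\em There is a tempered system of degree $k$.}

\proof
Fix $\delta$ with $2\beta<\mu/2$.

\step{Step 1: The Hilbert space.}
For $m\le\delta\log T/(2\log r_S)$ the sets $Y_m=A(r_T)S^m$ lie in $A(T^\delta)$. The numbers $M_m=\sum_{\gamma\in Y_m}\|\theta_T\|^2_{\gamma D}$ increase with $m$ and lie between $1$ and $T^{o(1)}$. So we can choose $m$ and $l\to\infty$, with $m+2l$ in this range, such that $M_{m+2l}/M_m\to1$. Put $Y=Y_{m+l}$, and consider the form
$$\vartheta_T=M_m^{-1/2}\,(\gamma^*\theta_T)_{\gamma\in Y}$$
with values in $\ell^2(Y)$. For fixed $g\in\Gamma$ we eventually have $Y_m\subset Yg\subset Y_{m+2l}$. Hence $\|\vartheta_T\|_{gD}\to1$. Also $\|\db\vartheta_T\|^2_{gD}\le T^{-\mu+o(1)}$. So on each coordinate ball, $\vartheta_T$ is at $L^2$ distance at most $T^{-\mu/2+o(1)}$ from a holomorphic form $h_T$.

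By Montel's theorem, a subsequence of the kernels $\sum_\gamma\vartheta_{T,\gamma}(x)\otimes\overline{\vartheta_{T,\gamma}(y)}$ converges in $L^2_{\rm loc}$ to a nonzero positive semidefinite kernel $K(x,y)$, holomorphic in $x$ and $\bar y$. Translation by $g$ replaces the index set $Y$ by $Yg$. The indices in the symmetric difference contribute $o(1)$ on each compact set, because $M_{m+2l}-M_m=o(M_m)$. So $K$ is invariant. Let $\Hc$ be the Hilbert space with reproducing kernel $K$, and let $(\theta_i)$ be an orthonormal basis.

\step{Step 2: Weak containment and closedness.}
The vectors $Kf$, for compactly supported test forms $f$, are dense in $\Hc$. Put $F_T(\gamma)=\langle f,\vartheta_{T,\gamma}\rangle$ for $\gamma\in Y$, and $F_T=0$ outside $Y$. By the same estimate of the symmetric difference, the diagonal matrix coefficient of $Kf$ is the pointwise limit of those of $F_T$ in the right regular representation. This is (1). For $k<n$, Stokes' formula for the invariant form $\sum\theta_i\wedge\overline{d\theta_i}\wedge\omega^{n-k-1}$ shows that all $\theta_i$ are closed.

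\step{Step 3: Condition (2).}
We may assume $k\ge1$. Inequality (\ref{catlin}) and lemma \ref{domin} give
$$\int_{E\cap D}\Theta[\vartheta_T]\le T^{2\beta-\mu+o(1)}.$$
In a coframe which diagonalizes $\Theta$, the number $\Theta[\theta]$ is at least $\lambda_k$ times the squared distance from $\theta$ to the line spanned by $\xi_1\wedge\dots\wedge\xi_k$. So on $E\cap D$ the distance from $\vartheta_T$ to this line, tensored with $\ell^2(Y)$, has $L^2$ norm at most $T^{-\mu/4}$.

Passing to a subsequence, we find a fixed coordinate ball $B$ with $\vol(E\cap D\cap B)\ge T^{-o(1)}$. For $k$-covectors $a,b$ put $Q(a,b)=((\iota_va)\wedge b)_v$, where $v$ runs through a basis of the $(k-1)$-vectors. By the Pl\"ucker relations, $Q$ vanishes on all pairs from a family if and only if the family lies on a decomposable line. The holomorphic maps
$$Q_T=\big(Q(h_{T,\gamma},h_{T,\gamma'})\big)_{\gamma,\gamma'\in Y}$$
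are uniformly bounded near $\bar B$, and $\int_{E\cap D\cap B}|Q_T|\le CT^{-\mu/4}$. Lemma \ref{remez}(1) shows that $\|Q_T\|_B\to0$. Now $|Q_T(x)|^2$ is a quadratic polynomial in $\sum h_{T,\gamma}(x)\otimes\overline{h_{T,\gamma}(x)}$, which converges to $K(x,x)$. Therefore $Q(\theta_i,\theta_j)=0$ on $B$, and hence on $U$.
\qed

\pnt{immers}{Proposition.}
{\em Suppose that $U$ is generically large and that $\Gamma$ has no infinite amenable normal subgroup. Then the map $\Phi$ of every tempered system has generic rank $n$. In particular, $k=n$.}

\proof
Let $m$ be the generic rank. Let $U^\circ$ be the set where some form of $\Hc$ is nonzero and $\Phi$ has rank $m$. It is invariant, and it is the complement of a proper analytic subset.

\step{Step 1: The image of $\Phi$.}
Each $x\in U^\circ$ determines the germ at $\Phi(x)$ of an $m$-dimensional submanifold of $\mathbb P(\Hc^*)$. These germs form a connected complex manifold $B$, which is Hausdorff by the identity theorem. We get a surjective submersion $\pi:U^\circ\to B$ and an immersion $B\to\mathbb P(\Hc^*)$. The Fubini--Study metric induces a K\"ahler form $\Omega$ on $B$, preserved by $\Gamma$. The isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting properly (see \cite{KN}). Let $G$ be the closure in it of the image of $\Gamma$, and let $G^0$ be the identity component.

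\step{Step 2: $\Gamma$ acts properly on $B$.}
The representation $\Hc\otimes\bar\Hc$ is weakly contained in the regular representation. The kernel of $\Gamma\to G$ fixes a line in $\Hc$, hence a vector in $\Hc\otimes\bar\Hc$. So it is amenable by Hulanicki's criterion (see \cite{BHV}). If $\gamma_1,\gamma_2$ generate a free group of rank two, then Kesten's bound \cite{Kes} gives
\begin{equation}\label{kesten}
|\langle\gamma_1\xi,\xi\rangle|^2+|\langle\gamma_2\xi,\xi\rangle|^2\le\sqrt3\qquad\mbox{for all unit vectors }\xi\in\Hc .
\end{equation}

Suppose that $G^0$ is not solvable. Its closed derived series ends in a nontrivial connected group $G'$ with dense commutator subgroup. The image of $\Gamma$ meets $G'$ in a dense subgroup. By Breuillard and Gelander \cite[Theorem 1.2]{BG}, every dense subgroup of such a Lie group contains a dense free subgroup. This free group contains noncommuting pairs arbitrarily close to the identity, and each of them generates a free group of rank two. Their lifts to $\Gamma$ move a given point of $B$ arbitrarily little, which contradicts (\ref{kesten}).

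Thus $G^0$ is solvable, and its preimage in $\Gamma$ is an amenable normal subgroup. By assumption this preimage is finite. Its image is dense in $G^0$, so $G^0$ is trivial. Hence $\Gamma\to G$ has finite kernel and discrete image.

\step{Step 3: The fibers of $\pi$.}
The form $\pi^*\Omega^m\wedge\omega^{n-m}$ is invariant. It is locally integrable on $U$, because locally $\Phi$ becomes holomorphic after a proper modification. By step 2, it has finite integral over $\pi^{-1}(B_0)$ for any open $B_0\Subset B$. So almost every fiber of $\pi$ has finite volume. By Bishop's theorem \cite{Bis} the closure of such a fiber is analytic in $U$. By Lelong's lower bound for the volume in a ball, this closure is compact. These fibers fill a set of positive measure. As $U$ is generically large, we conclude that $m=n$.

For the system of proposition \ref{exist} we have $m\le k$. So $k=n$.
\qed

\section{The square integrable forms}\label{MAIN}

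\pnt{nonvan}{Proposition.}
{\em If $k=n$, then $U$ carries a nonzero $L^2$ holomorphic $n$-form.}

\proof
By (\ref{E}) we now have $\Theta\ge T^{-o(1)}\omega$ on $E$.

\step{Step 1: $h_0=0$.}
Let $w$ be given by lemma \ref{domin} for $Y=A(T^\delta)$. Then
$$\int_{YD}\omega_w^n\ge|Y|\,T^{-2n\beta-o(1)}.$$
The function $g=g_{T^{1+\delta}}$ is at most $-T$ on $YD$. Let $v$ be a regularized maximum of $3g/T$ and $w-2$. It equals $w-2$ on $YD$, vanishes outside the support of $g$, and satisfies $3\omega/T+\ddb v\ge0$. Stokes' formula gives
$$\int_{YD}\omega_w^n\le\int_{{\rm supp}\,g}(3\omega/T+\ddb v)^n=(3/T)^n\int_{{\rm supp}\,g}\omega^n\le CT^{n\delta}.$$
So $h_0\le n\delta+2n\beta$, and we let $\delta\to0$.

\step{Step 2: A lower bound in degree $n$.}
Let $\Sc^j$ be the spectral subspace of the $\db$-Laplacian $\Delta$ on $L^2$ forms of type $(j,0)$, for the interval $[0,T^{-\mu/2}]$. Let $b_j$ be the sum of the pointwise squared norms over an orthonormal basis. The von Neumann dimension of $\Sc^j$ is $\int_{U/\Gamma}b_j$.

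The projection $\theta'$ of $\theta_T$ to $\Sc^n$ satisfies $\|\theta_T-\theta'\|^2\le T^{\mu/2}\|\db\theta_T\|^2\to0$. We integrate the inequality $|\theta'|^2\le\|\theta'\|^2b_n$ over $A(r_T)D$. Since $|A(r_T)|\le T^{o(1)}$ by step 1, we find $\dim_\Gamma\Sc^n\ge T^{-o(1)}$.

\step{Step 3: An upper bound in degree $n-1$.}
Let $\theta\in\Sc^{n-1}$ have norm $1$. By (\ref{catlin}) and lemma \ref{domin} for $Y=\{\gamma\}$, we have $\|\theta\|^2_{E\cap\gamma D}\le T^{-\mu/2+o(1)}$. We apply lemma \ref{remez}(2) with a small $\eps$ and take the supremum over $\gamma$. This gives the same bound for $\|\theta\|^2_{\gamma D}$. Also $\|\Delta^i\theta\|\le T^{-\mu/2}$ for $i\ge1$. Elliptic estimates now show that $|\theta|^2\le T^{-\mu/2+o(1)}$ everywhere. Hence $\dim_\Gamma\Sc^{n-1}\le T^{-\mu/2+o(1)}$.

\step{Step 4: Conclusion.}
The operators $\db$ and $\sharp$ commute with $\Delta$. So $\db$ defines a bounded equivariant map $\Sc^n\to(\Sc^{n-1})^\sharp$. By steps 2 and 3 it is not injective for large $T$.
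\qed

\pnt{vanish}{Proposition.}
{\em Suppose that $k=n$. Let $U'$ be a connected K\"ahler manifold with a proper cocompact action of a discrete group $\Gamma'$ by holomorphic isometries. Let $f:U'\to U$ be a holomorphic map which is equivariant for a homomorphism $\Gamma'\to\Gamma$. Assume that $f$ is a covering, or proper and surjective. Then every $L^2$ holomorphic form $\theta$ on $U'$ satisfies $f^*\xi\wedge\theta=0$ for all $(1,0)$-forms $\xi$ on $U$. In particular, $\theta=0$ if its degree is less than $n$.}

\proof
Let $w$ be given by lemma \ref{domin} for $Y=\{1\}$. The derivative of $f$ is bounded. So (\ref{catlin}) applies on $U'$ to $w\circ f$, with $\eps=C/T$, and yields
$$\int_{f^{-1}(E\cap D)}(f^*\omega)[\theta]\le T^{-1+o(1)}.$$
A fixed compact subset of $U'$ meets $f^{-1}(E\cap D)$ in a set of volume at least $T^{-o(1)}$. For a covering this is clear. For a proper map it holds because the general fibers have a constant positive volume. Lemma \ref{remez}(1), with $\eps$ arbitrary, now shows that the holomorphic forms $f^*dz_l\wedge\theta$ vanish on some ball, where the $z_l$ are local coordinates on $U$. The identity theorem finishes the proof.
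\qed

\pnt{main}{Theorem.}
{\em Let $X$ be a smooth projective variety, and let $U\to X$ be a Galois cover whose group $\Gamma$ has no infinite amenable normal subgroup. Put $d=\dim\Sh_\Gamma(X)$.

(1) For $j<d$, every $L^2$ holomorphic $j$-form on $U$ is zero.

(2) There are nonzero $L^2$ holomorphic $d$-forms on $U$, and any two of them are pointwise proportional. They define a meromorphic map of generic rank $d$ which is constant on the lifts of the general fibers of $\sh_\Gamma$. Thus $\sh_\Gamma$ is the fibration defined by these forms.

(3) If $d=\dim X$, then $\chi(X,K_X)>0$, and the universal cover of $X$ also carries nonzero $L^2$ holomorphic forms of top degree.}

\proof
If $d=0$, then $\Gamma$ is finite and the assertions are clear. So let $d\ge1$.

\step{Step 1: A cover of the base.}
Blowing up $X$ changes neither $\pi_1(X)$ nor the $L^2$ holomorphic forms. So we may assume that $\sh_\Gamma$ is a morphism onto a smooth projective variety $Y$, smooth over the complement $Y^\circ$ of a divisor with normal crossings. The image $N\subset\Gamma$ of the fundamental group of a general fiber is finite and normal. We obtain a Galois cover of $Y^\circ$ with group $\Gamma/N$.

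Each boundary divisor is dominated by a divisor of $X$, so its meridian has finite order in $\Gamma/N$. The local fundamental groups are generated by commuting meridians, and therefore have finite image. Hence the cover extends to a normal branched cover $\tilde Y\to Y$, on which $\Gamma/N$ acts properly with quotient $Y$.

Let $\hat Y\to\tilde Y$ be an equivariant projective resolution. The pullback of a sufficiently ample bundle on $Y$, twisted by a relatively ample exceptional divisor, has an invariant metric of positive curvature. So $(\hat Y,\Gamma/N)$ is as in \ref{setup}. It is generically large by \ref{shaf}, and $\Gamma/N$ has no infinite amenable normal subgroup. An equivariant projective modification $U'$ of $U$ admits a proper surjection $f:U'\to\hat Y$ with connected general fibers.

\step{Step 2: Proof of (1) and (2).}
By proposition \ref{immers}, the number $k$ of $\hat Y$ equals $d$. Proposition \ref{vanish} gives (1). It also shows that, near a general fiber of $f$, an $L^2$ holomorphic $d$-form is a function times the pullback of a local volume form. So the ratios of such forms are constant on these fibers.

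By proposition \ref{nonvan}, the space of $L^2$ holomorphic $d$-forms on $\hat Y$ is nonzero. It embeds in a multiple of the regular representation, so it is a tempered system. By proposition \ref{immers} it defines a map of rank $d$. Its elements pull back to $L^2$ forms on $U$. This proves (2).

\step{Step 3: Proof of (3).}
For any Galois cover of $X$, let $h^j$ be the von Neumann dimension of its space of $L^2$ holomorphic $j$-forms. Atiyah's index theorem \cite{Ati} and the K\"ahler identities give
$$\chi(X,K_X)=\sum_j(-1)^{\dim X-j}h^j .$$
For the cover $U$ the right side is positive by (1) and (2). For the universal cover, $h^j=0$ for $j<\dim X$ by proposition \ref{vanish}. So the remaining term is positive.
\qed

\pnt{EL}{Corollary.}
{\em Let $X$ be a smooth projective variety with $\chi(X,K_X)\le0$. Then $X$ has a rational fibration whose general fiber $F$ has positive dimension, such that the image of $\pi_1(F)$ in $\pi_1(X)$ is amenable.}

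\proof
Let $\Gamma$ be the quotient of $\pi_1(X)$ by its largest amenable normal subgroup. It has no nontrivial amenable normal subgroup. By theorem \ref{main}(3), the fibers of $\sh_\Gamma$ have positive dimension. Their fundamental groups have finite image in $\Gamma$, hence amenable image in $\pi_1(X)$.
\qed

\pnt{nonam}{Corollary.}
{\em If $\pi_1(X)$ is not amenable, then some infinite Galois cover of $X$ carries a nonzero $L^2$ holomorphic form.}

\proof The group $\Gamma$ of the preceding proof is infinite. \qed

\pnt{gt}{Remark.}
In case (3) of the theorem, $X$ is of general type by \cite[Chapter 13]{Kol}. This much also follows from Campana's core fibration and the abelianity theorem \cite{OA3}. General type alone does not give the strict inequality: Ein and Lazarsfeld \cite{EL} construct a threefold of general type and maximal Albanese dimension with $\chi(X,K_X)=0$.

\section{Some examples}

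\pnt{ex1}{Quotients of products.}
Let $X=(C_1\times C_2)/G$ be a free quotient of a product of curves of positive genus, as in \cite[Section 7]{Hei}, and let $\Gamma=\pi_1(X)$. Then $d=2$. If both genera are at least two, then $U$ is the bidisc and the map of theorem \ref{main} is its Bergman embedding. If one curve is elliptic, then $U$ has a factor $\mathbb C$ and carries no nonzero $L^2$ holomorphic form. So the hypothesis on $\Gamma$ cannot be dropped.

\pnt{ex2}{Kazhdan groups.}
Suppose that $\pi_1(X)$ is infinite and has property (T). Then it has only finitely many unitary representations of each rank, up to conjugation. So all the generalized Albanese varieties of \cite{Hei} are points. But $\pi_1(X)$ is not amenable. Hence, on the cover of corollary \ref{nonam}, the square integrable forms define a nonconstant map.

\pnt{ex3}{Groups without finite quotients.}
Suppose that $X$ has a generically large Galois cover whose group $\Gamma$ is simple and not amenable. By Malcev's theorem, every finite dimensional representation of $\Gamma$, over any field, is trivial. Theorem \ref{main} nevertheless gives $\chi(X,K_X)>0$.

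\end{document}
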